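\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newcommand{\eps}{\varepsilon}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cB}{\overline{B}}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\Cdim}{Confdim}
\DeclareMathOperator{\md}{mod}

\begin{document}

\title[Co-Hopfian carpet groups]{Quasi-isometrically co-Hopfian hyperbolic groups with Sierpi\'nski carpet boundary}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that there are hyperbolic groups whose boundary is a Sierpi\'nski carpet and admits no quasisymmetric embedding onto a proper subset of itself. This answers the carpet case of a question of Kapovich and Lukyanenko. The conclusion holds for every convex cocompact Kleinian group $G$ whose limit set is a carpet with the combinatorial Loewner property. More generally, a quasi-isometric embedding of a hyperbolic group $H$ into such a group $G$ is either a quasi-isometry, or the conformal dimension of $\partial H$ is strictly smaller than that of $\partial G$. We do not assume that the conformal dimension is attained.
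\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{QS co-Hopfian group boundaries}

A metric space is \emph{quasisymmetrically (QS) co-Hopfian} if it has no quasisymmetric embedding onto a proper subset of itself. A finitely generated group is \emph{quasi-isometrically co-Hopfian} if all of its quasi-isometric self-embeddings are quasi-isometries. A hyperbolic group has the second property whenever its boundary has the first.

Spheres are QS co-Hopfian for topological reasons. The Sierpi\'nski carpet, on the other hand, has a topological copy of itself in each of its open subsets. Merenkov \cite{Mer10} nevertheless found a QS co-Hopfian metric on the carpet, and Hakobyan \cite{Hak} did the same for the Menger curve and for Sierpi\'nski spaces of all dimensions. Their spaces are built by cutting slits and do not come from groups. Kapovich and Lukyanenko \cite[Section 1]{KL} asked whether the boundary of a hyperbolic group can be QS co-Hopfian without being topologically co-Hopfian, and in particular whether it can be a carpet or a Menger curve. The problem is also recorded in \cite[Section 1.3]{Hak}. We solve it for the carpet.

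\begin{theorem}\label{thm:examples}
For every $m\geq4$ the boundary of the hyperbolic group
\[
W_m=\langle s_1,\dots,s_4\mid s_i^2=1,\ (s_is_j)^m=1\text{ for }i\neq j\rangle
\]
is a QS co-Hopfian Sierpi\'nski carpet. In particular $W_m$ is quasi-isometrically co-Hopfian. These groups form infinitely many quasi-isometry classes.
\end{theorem}

Bourdon and Kleiner \cite{BK13} showed that $\partial W_m$ has the \emph{combinatorial Loewner property} (CLP), a discrete modulus estimate recalled in Section \ref{sec:prelim}. Theorem \ref{thm:examples} follows from their work and the next result, which is proved in Section \ref{sec:cohopf}.

\begin{theorem}\label{thm:main}
Let $G$ be a convex cocompact Kleinian group whose limit set $\La$ is a Sierpi\'nski carpet with the CLP. Then $\La$ is QS co-Hopfian. If $\La$ is round, then every QS embedding $\La\to\La$ is the restriction of a M\"obius transformation preserving $\La$.
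\end{theorem}

Bonk, Kleiner and Merenkov \cite{BKM} proved that QS maps of $\La$ \emph{onto} a round carpet are M\"obius, and Merenkov \cite{Mer14} proved the same for maps between \emph{open} subsets of round group carpets. In Theorem \ref{thm:main} nothing is assumed about the image, which a priori may be nowhere dense.

\subsection{Conformal dimension and embeddings}

We write $\Cdim Z$ for the infimum of the Hausdorff dimensions of Ahlfors regular spaces quasisymmetric to $Z$. A subset $S$ of a metric space $Z$ is \emph{porous} if there is $\kappa>0$ such that every ball $B(x,t)$, with $x\in S$ and $t\leq\diam Z$, contains a ball of $Z$ of radius $\kappa t$ that misses $S$.

\begin{theorem}\label{thm:porous}
Let $\La$ be a round carpet with the CLP of exponent $Q$. Then $\Cdim S<Q$ for every compact, uniformly perfect, porous set $S\subset\La$.
\end{theorem}

No group is involved here. The standard square carpet has the CLP \cite{BK13} and is quasisymmetric to a round carpet \cite{Bon}, so the theorem applies to it too.

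Conformal dimension cannot decrease under a quasi-isometric embedding of hyperbolic groups. For the targets considered here we determine the case of equality.

\begin{theorem}\label{thm:equality}
Let $G$ be as in Theorem \ref{thm:main}, and let $H$ be any hyperbolic group with $\Cdim\partial H\geq\Cdim\partial G$. Then every quasi-isometric embedding $H\to G$ is a quasi-isometry.
\end{theorem}

\begin{corollary}\label{cor:algebraic}
Let $G$ be as in Theorem \ref{thm:main}. If $H<G$ is finitely generated, non-elementary and of infinite index, then $\Cdim\partial H<\Cdim\partial G$. In particular, no finite index subgroup of $G$ is isomorphic to an infinite index subgroup.
\end{corollary}

The last property fails for some one-ended hyperbolic groups with local cut points in the boundary, by work of Stark and Woodhouse \cite{SW}.

\subsection{The method}

The proofs in \cite{Mer10,Hak} use a metric that attains the conformal dimension and a distinguished family of curves of positive modulus. We have neither, and we work instead with a M\"obius invariant energy at the critical exponent $Q$. Let $u$ be a function of least energy between two continua. A planar argument shows that its energy measure $\mu$ is doubling.

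Now let $f$ be a QS self-embedding. At each location and scale, either $f$ is close to a M\"obius symmetry of $\La$, or its image leaves a gap of definite size. We pull $u$ back by the approximating symmetries. This costs nothing where they exist, and it saves the energy of all the gaps at larger scales. Minimality of $u$ then forces the measure of the gaps to grow exponentially, which the doubling property forbids.

Several ingredients have known precedents. Energies built from discrete modulus estimates on the square carpet appear in the work of Kigami \cite{Kig} and Murugan and Shimizu \cite{MS}. The straightening of functions goes back to Lebesgue. Counting sign changes is a classical tool for planar elliptic equations, see \cite{Ale}. Rescaling by the group is used as in \cite{BoK}.

Section \ref{sec:prelim} contains background material. In Section \ref{sec:energy} we construct the potentials, and in Section \ref{sec:doubling} we prove the doubling property. Theorem \ref{thm:porous} is proved in Section \ref{sec:porous}. Section \ref{sec:gaps} establishes the alternative between symmetries and gaps. In Section \ref{sec:cohopf} we state the main estimate and deduce the remaining theorems from it. The estimate is proved in Section \ref{sec:proof}. Open problems are collected in Section \ref{sec:remarks}.

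\section{Background and Preliminaries}\label{sec:prelim}

We write $B(x,r)$ and $\cB(x,r)$ for open and closed balls. For $x\in\C$ these are Euclidean discs. M\"obius transformations may reverse orientation.

\subsection{QS maps and boundaries of groups}

An embedding $f$ is \emph{$\eta$-quasisymmetric}, where $\eta$ is a homeomorphism of $[0,\infty)$, if
\[
\frac{d(f(x),f(y))}{d(f(x),f(z))}\leq\eta\left(\frac{d(x,y)}{d(x,z)}\right)
\]
for all distinct $x,y,z$. Quasi-M\"obius maps are defined in the same way with cross-ratios. QS maps are quasi-M\"obius, quantitatively. We use the following standard facts, see \cite{Hei,BS,BoK}.

\begin{itemize}
\item[(F1)] The boundary of a non-elementary hyperbolic group is doubling and uniformly perfect. The group acts on it by uniformly quasi-M\"obius maps, and for some $\theta>0$ it can move every triple of distinct points to a $\theta$-separated triple.
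\item[(F2)] A quasi-isometric embedding of hyperbolic groups induces a QS embedding of the boundaries. It is a quasi-isometry if the latter is onto.
\item[(F3)] Consider a uniformly quasi-M\"obius family of embeddings between two compact spaces, each of which takes some $\theta$-separated triple to a $\theta$-separated triple. Then the family is uniformly QS, and every sequence in it has a subsequence converging uniformly to a QS embedding.
\end{itemize}

\subsection{Round carpets}

A \emph{round carpet} is a set $\La\subset\widehat\C$ with empty interior whose complement is a union of open round discs with disjoint closures, the \emph{peripheral discs}. We always normalize so that $\La\subset\C$ and $\diam\La=1$.

\begin{theorem}[Bonk, Kleiner, Merenkov \cite{BKM}]\label{thm:BKM}
Every QS homeomorphism between round carpets of area zero is the restriction of a M\"obius transformation.
\end{theorem}

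Let $\cG$ be the group of all M\"obius transformations preserving $\La$. It is closed. Its identity component preserves every peripheral disc and hence fixes $\La$ pointwise. So $\cG$ is discrete. We call $\La$ a \emph{round group carpet} if it has area zero and $\cG$ acts cocompactly on triples of distinct points of $\La$.

The limit set of a convex cocompact Kleinian group is quasisymmetric to the boundary of the group. If it is a carpet, it has area zero, and by \cite{Bon} a quasiconformal map of the sphere takes it to a round carpet. By Theorem \ref{thm:BKM} the result is a round group carpet.

\begin{lemma}\label{lem:round}
If $D\subset\widehat\C$ is an open or closed round disc, then $D\cap\La$ is path connected. Any $x,y\in\La$ are joined in $\La$ by a curve of length at most $\frac\pi2|x-y|$.
\end{lemma}

\begin{proof}
Join two points of $D\cap\La$ by a circular arc in $D$. Whenever it crosses a peripheral disc $D_j$, replace the crossing by an arc of the connected set $D\cap\partial D_j$. This gives a curve, because the diameters of the $D_j$ tend to $0$. For the second claim start with the segment $[x,y]$ and use the shorter arcs.
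\end{proof}

\subsection{Combinatorial modulus}

For $s>0$ fix a maximal $s$-separated set $\mathcal N_s\subset\La$. A function $\rho:\mathcal N_s\to[0,\infty)$ is \emph{admissible} for a curve family $\Gamma$ if
\[
\sum_{v:\,B(v,s)\cap\gamma\neq\emptyset}\rho(v)\geq1\qquad\text{for all }\gamma\in\Gamma .
\]
Let $\md_{Q,s}\Gamma$ be the infimum of $\sum\rho(v)^Q$ over all admissible $\rho$. It is monotone and subadditive in $\Gamma$.

Following \cite{BK13}, $\La$ has the \emph{CLP of exponent $Q>1$} if there are positive increasing functions $\phi,\psi$, with $\psi(t)\to0$ as $t\to0$, such that the following holds. If $E,F\subset\La$ are disjoint non-degenerate continua, $d=\min(\diam E,\diam F)$ and $s\leq d$, then the family $\Gamma(E,F)$ of curves in $\La$ joining them satisfies
\begin{equation}\label{eq:CLP}
\phi\left(\frac d{\dist(E,F)}\right)\leq\md_{Q,s}\Gamma(E,F)\leq\psi\left(\frac d{\dist(E,F)}\right).
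\end{equation}
The CLP and its exponent are QS invariant. For boundaries of hyperbolic groups and for the square carpet the exponent equals the conformal dimension. See \cite[Sections 2 and 3]{BK13} and \cite{Car}.

From now on $\La$ is a round carpet with the CLP of exponent $Q$. Unless stated otherwise, $C$ and $c$ are positive constants depending only on $\La$.

\begin{lemma}\label{lem:local}
There are $\la\geq100$ and $c_0>0$ with the following property. Let $x\in\La$ and $r\leq r_0:=1/(4\la)$. Let $E,F\subset\La\cap\cB(x,4r)$ be disjoint continua of diameter at least $r/2$. Suppose each of $y_1,y_2\in\La$ has distance at least $r/4$ from one of $E,F$. Then the curves of $\Gamma(E,F)$ contained in
\[
B(x,\la r)\setminus\big(\cB(y_1,r/\la)\cup\cB(y_2,r/\la)\big)
\]
form a family with $\md_{Q,s}\geq c_0$ for all $s\leq r/\la$.
\end{lemma}

\begin{proof}
The whole family has modulus at least $\phi(1/16)$. A discarded curve joins $\La\cap\cB(x,4r)$ to $\La\setminus B(x,\la r)$, or it joins $\La\cap\cB(y_i,r/\la)$ to $\La\setminus B(y_i,r/4)$ for some $i$. These sets are continua by Lemma \ref{lem:round}. By \eqref{eq:CLP}, each of the three families has modulus at most $\psi(8/(\la-4))$. For large $\la$ this is less than $\phi(1/16)/4$.
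\end{proof}

We also need one half of the description of conformal dimension by moduli. Let $S$ be a compact, doubling, uniformly perfect space and let $b$ be a sufficiently large constant. Given $x\in S$, $r>0$ and $0<\sigma<1$, take a maximal $\sigma r$-separated subset of $S$. Consider the chains of distinct points $v_1,\dots,v_n$ of this subset with
\[
v_1\in B(x,r),\qquad v_n\notin B(x,2r),\qquad d(v_k,v_{k+1})\leq b\sigma r .
\]
Minimize $\sum\rho(v)^p$ over all $\rho\geq0$ with $\sum_k\rho(v_k)\geq1$ on every chain. Let $M_p(\sigma)$ be the supremum of these minima over all choices.

\begin{theorem}[Carrasco Piaggio \cite{Car}, see also \cite{Mur}]\label{thm:Car}
If $M_p(\sigma)\to0$ as $\sigma\to0$, then $\Cdim S\leq p$.
\end{theorem}

\section{Energy and potentials}\label{sec:energy}

\subsection{Energy at one scale}

For a function $w$ on $\La$ and $A\subset\C$, let $\osc(w,A)$ be the oscillation of $w$ on $A\cap\La$. It is $0$ if this set is empty. For $s>0$ put
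\[
e_s(w;A)=\frac1{s^2}\int_A\osc(w,B(y,s))^Q\,dy,\qquad e_s(w)=e_s(w;\C),
\]
where $dy$ is area measure.

\begin{lemma}\label{lem:lower}
Let $x\in\La$ and $0<4\la t\leq R\leq r_0$. Let $C_0,C_1\subset\La$ be continua, each meeting both $\cB(x,t)$ and $\La\setminus B(x,R)$. Let $w$ be continuous on $\La\cap B(x,2R)$, and suppose that on this set $w\leq m$ on $C_0$ and $w\geq m+a$ on $C_1$, where $a>0$. Then
\[
e_s(w;B(x,R))\geq c\,a^Q\log(R/t)\qquad\text{for all }s\leq t/(2\la).
\]
\end{lemma}

\begin{proof}
Let $t\leq r\leq R/(2\la)$. Both $C_0$ and $C_1$ contain continua that lie in the annulus $\cB(x,2r)\setminus B(x,r)$ and cross it. Apply Lemma \ref{lem:local} to these with $y_1=y_2=x$, at scale $s/2$. Put $\rho(v)=\osc(w,B(v,s/2))/a$ if $B(v,s/2)$ meets $B(x,\la r)\setminus\cB(x,r/\la)$, and $\rho(v)=0$ otherwise. This function is admissible, so $\sum\rho(v)^Q\geq c_0$.

The discs $B(v,s/4)$ are disjoint, and $B(v,s/2)\subset B(y,s)$ for $y\in B(v,s/4)$. Hence
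\[
e_s\big(w;B(x,2\la r)\setminus\cB(x,r/(2\la))\big)\geq c\,a^Q .
\]
For $r=(4\la^2)^kt$, $k=0,1,\dots$, these annuli are disjoint. Summing over them gives the claim.
\end{proof}

\subsection{Condensers and cutoff functions}

The \emph{condenser} with center $z\in\La$ and radius $r\leq r_0/2$ is the pair of continua
\[
E=\La\cap\cB(z,r),\qquad F=\La\setminus B(z,2r).
\]
Both have diameter at least $r$. A \emph{test function} is a continuous $w:\La\to[0,1]$ with $w=0$ on $E$ and $w=1$ on $F$. It is \emph{straight} if $\{w\leq m\}$ and $\{w\geq m\}$ are connected for all $m\in[0,1]$.

Let $w$ be straight and $x\in\La$. Apply Lemma \ref{lem:lower} to the continua $\{w\leq\min_{\cB(x,t)}w\}\supset E$ and $\{w\geq\max_{\cB(x,t)}w\}\supset F$. This gives
\begin{equation}\label{eq:straight}
\osc(w,\cB(x,t))^Q\log(R/t)\leq C\,e_s(w;B(x,R))
\end{equation}
whenever $4\la t\leq R\leq r/2$ and $s\leq t/(2\la)$.

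\begin{lemma}\label{lem:straighten}
For every test function $w$ there is a straight test function $w^*$ with $\osc(w^*,D)\leq\osc(w,D)$ for all discs $D$.
\end{lemma}

\begin{proof}
Let $w_1(x)$ be the supremum of $\min_\gamma w$ over all curves $\gamma\subset\La$ from $x$ to $F$. Then $w_1\leq w$. If $x,y\in D\cap\La$, then Lemma \ref{lem:round} gives
\[
w_1(y)\geq\min\{w_1(x),\inf\nolimits_{D\cap\La}w\}\geq w_1(x)-\osc(w,D).
\]
So $w_1$ is a test function and no oscillation has increased. The sets $\{w_1>m\}$ are connected.

Next let $w^*(x)$ be the infimum of $\max_\gamma w_1$ over all curves from $x$ to $E$. In the same way $w^*\geq w_1$ is a test function, no oscillation has increased, and the sets $\{w^*<m\}$ are connected.

Suppose that $w^*(x)>m\geq w_1(x)$, and pick $m'\in(m,w^*(x))$. Follow a curve from $x$ to $F$ until $w_1$ first equals $m'$. Each point $y$ passed on the way satisfies $w^*(x)\leq\max\{m',w^*(y)\}$, so $w^*(y)>m$. Thus $x$ is joined to $\{w_1>m\}$ within $\{w^*>m\}$, and the latter set is connected. The sets $\{w^*\geq m\}$ and $\{w^*\leq m\}$ are now decreasing intersections of continua, or all of $\La$.
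\end{proof}

\begin{lemma}\label{lem:compact}
Let $w_k$ be straight test functions for one condenser. Suppose that $e_{s_k}(w_k)\leq C$ for some $s_k\to0$. Then a subsequence converges uniformly to a straight test function $w$ with $\sup_te_t(w)\leq C'$ and
\begin{equation}\label{eq:modcont}
\osc(w,\cB(x,t))^Q\leq\frac{C'}{\log(r/2t)}\qquad\text{for }x\in\La,\ t\leq\frac r{8\la}.
\end{equation}
Here $C'$ depends only on $C$ and $\La$.
\end{lemma}

\begin{proof}
Inequality \eqref{eq:straight} with $R=r/2$ gives equicontinuity and \eqref{eq:modcont}. The limit is straight because Hausdorff limits of continua are continua.

Let $t\leq r/(16\la)$ and let $k$ be large. By \eqref{eq:straight},
\[
\osc(w_k,B(y,t))^Q\leq C\,e_{s_k}(w_k;B(y,9\la t))\qquad\text{for all }y\in\C .
\]
Integrating in $y$ and letting $k\to\infty$ bounds $e_t(w)$. For larger $t$, only discs that meet $B(z,2r)$ contribute, so $e_t(w)\leq\pi(t+2r)^2/t^2\leq C'$.
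\end{proof}

\begin{lemma}\label{lem:cutoff}
For $z\in\La$ and $r\leq r_0/2$ there is a continuous $\chi_{z,r}:\La\to[0,1]$ that equals $1$ on $\cB(z,r)$, vanishes outside $B(z,2r)$, and satisfies $\sup_se_s(\chi_{z,r})\leq C$.
\end{lemma}

\begin{proof}
Let $s<r/10$. By \eqref{eq:CLP} there is an admissible $\rho$ for $\Gamma(E,F)$ at scale $s$ with $\sum\rho^Q\leq C$. Put $g=s^{-1}\sum_v\rho(v)\mathbf 1_{B(v,2s)}$, and let $w(x)$ be the minimum of $1$ and the infimum of $\int_\gamma g$ over rectifiable curves $\gamma\subset\La$ from $E$ to $x$.

A curve from $E$ to $F$ that meets $B(v,s)$ has length at least $s$ in $B(v,2s)$. So $w=1$ on $F$. By Lemma \ref{lem:round}, $w$ is Lipschitz and $\osc(w,B(y,s))\leq C\sum_{|v-y|\leq10s}\rho(v)$. Hence $w$ is a test function with $e_s(w)\leq C$. Straighten it, let $s\to0$, apply Lemma \ref{lem:compact}, and subtract the limit from $1$.
\end{proof}

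\subsection{Potentials}

For $0<\eps<1$ define
\begin{equation}\label{eq:energy}
\cE_\eps(w;A)=\eps\int_0^1e_s(w;A)\,s^{\eps-1}ds=\eps\int_0^1\!\!\int_A\osc(w,B(y,s))^Q\,s^\eps\,\frac{dy\,ds}{s^3},
\end{equation}
and $\cE_\eps(w)=\cE_\eps(w;\C)$. The probability measure $\eps s^{\eps-1}ds$ gives mass $\sigma^\eps$ to $(0,\sigma)$. So, for uniformly bounded functions and fixed $\sigma>0$, the discs of radius at least $\sigma$ contribute $o(1)$ as $\eps\to0$. \emph{We may therefore always restrict attention to discs that are as small as we like.}

Fix a condenser. By Lemmas \ref{lem:cutoff} and \ref{lem:straighten} there are straight test functions $u_\eps$ such that $\cE_\eps(u_\eps)\leq C$, and such that $\cE_\eps(u_\eps)$ is within $\eps$ of the infimum over all test functions. Then $e_s(u_\eps)\leq2C$ for some $s\leq2^{-1/\eps}$. By Lemma \ref{lem:compact}, along a sequence $\eps\to0$ we have
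\[
u_\eps\to u\ \text{ uniformly},\qquad\mu_\eps:=\cE_\eps(u_\eps;\cdot)\to\mu\ \text{ weakly}.
\]
All limits in $\eps$ are taken along this sequence. We call $u$ a \emph{potential} and $\mu$ its \emph{energy measure}. The function $u$ is straight and satisfies \eqref{eq:modcont}. The measure $\mu$ is carried by $\La$, and $\mu(\La)\leq C$.

Truncation does not increase energy. Hence, if $w_\eps$ are continuous and $w_\eps=u_\eps$ on $E\cup F$, then
\begin{equation}\label{eq:min}
\liminf_{\eps\to0}\cE_\eps(w_\eps)\geq\mu(\La).
\end{equation}
Applying \eqref{eq:straight} to $u_\eps$, integrating in $s$ and passing to the limit, we also get
\begin{equation}\label{eq:osc-mu}
\osc(u,\cB(x,t))^Q\leq C\mu(\cB(x,4\la t))\qquad\text{for }x\in\La,\ t\leq r/(8\la).
\end{equation}

Call a disc \emph{free} if it is centered on $\La$ and misses $E\cup F$. A free disc has radius at most $2r$.

\begin{lemma}\label{lem:cacc}
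Let $B(x,4R)$ be free. Let $V$ be a component of $\{u<m\}\cap B(x,4R)$, and suppose that $u\geq m-a$ on $V$. Then
\[
\mu(V\cap B(x,R))\leq Ca^Q .
\]
The same holds with $-u$ in place of $u$. In particular,
\begin{equation}\label{eq:mu-osc}
\mu(B(x,R))\leq C\osc(u,B(x,4R))^Q .
\end{equation}
\end{lemma}

\begin{proof}
Let $K\subset V\cap B(x,R)$ be compact, and choose $\nu>0$ with $u<m-\nu$ on $K$. Put
\[
\zeta=m-\nu-2a(1-\chi_{x,R}).
\]
Let $w_\eps=\max(u_\eps,\zeta)$ on $V$ and $w_\eps=u_\eps$ elsewhere.

At a point of the boundary of $V$ in $\La$, either $u=m$ or $\chi_{x,R}=0$. In both cases $\zeta<u$. So for small $\eps$ we have $w_\eps=u_\eps$ on a fixed neighborhood of this boundary. Thus $w_\eps$ is continuous, and for small discs $D$,
\[
\osc(w_\eps,D)^Q\leq\osc(u_\eps,D)^Q+\osc(\zeta,D)^Q .
\]
If $D$ is centered in a small fixed open neighborhood $O\subset\C$ of $K$, then $w_\eps=\zeta$ on $D\cap\La$ and the first term on the right can be dropped. Therefore
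\[
\cE_\eps(w_\eps)\leq\cE_\eps(u_\eps)-\mu_\eps(O)+Ca^Q+o(1).
\]
Now \eqref{eq:min} gives $\mu(K)\leq\mu(O)\leq Ca^Q$. For \eqref{eq:mu-osc}, take $m$ slightly larger than the supremum of $u$ on $B(x,4R)$.
\end{proof}

\section{Energy measures are doubling}\label{sec:doubling}

We keep the notation of Section \ref{sec:energy}. No constant in this section depends on the condenser.

\begin{theorem}\label{thm:doubling}
If $B(x,2\la t)$ is free, then $\osc(u,\cB(x,2t))\leq C\osc(u,\cB(x,t))$.
\end{theorem}

The proof uses the following lemma. It says that if $u$ leaves an interval abruptly, then it leaves through both ends.

\begin{lemma}\label{lem:arms}
There is $\delta\in(0,1)$ with the following property. Let $B(y,R)$ be free, let $h>0$, and put
\[
P^+=\{u\geq m+h\},\qquad P^-=\{u\leq m-h\}.
\]
Suppose that $|u(y)-m|\leq h/2$ and $\dist(y,P^+\cup P^-)\leq\delta R$. Then $y$ is joined to each of $P^+$ and $P^-$ by a curve in $\La\cap B(y,R)$ that meets $P^+\cup P^-$ only at its endpoint.
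\end{lemma}

\begin{proof}
Let $V$ be the component of $(\La\cap B(y,R))\setminus(P^+\cup P^-)$ containing $y$. Since $\La\cap\cB(y,\delta R)$ is connected, $\overline V$ meets $P^+\cup P^-$ in $\cB(y,\delta R)$. By symmetry we may assume that it meets $P^+$ there. As $\La$ is locally path connected, it is enough to show that $\overline V$ meets $P^-$ in $B(y,R)$.

Suppose it does not. Then $V$ is a component of $\{u<m+h\}\cap B(y,R)$, and $u>m-h$ on $V$. By Lemma \ref{lem:cacc},
\begin{equation}\label{eq:arms}
\mu(V\cap B(y,R/4))\leq Ch^Q .
\end{equation}

Let $w_\eps=\max(m+\frac34h-u_\eps,0)$ on $V$, and $w_\eps=0$ on the rest of $\La\cap B(y,R)$. For small $\eps$ this function is continuous. It vanishes on $P^+$, which is a continuum that meets $\cB(y,\delta R)$ and contains $F$.

The set $\{u\leq m+h/2\}$ is a continuum containing $y$ and $E$. So it has a subcontinuum in $\cB(y,R/8)$ that joins $y$ to the boundary circle. This subcontinuum lies in $V$, and $w_\eps\geq h/8$ on it. For $\delta\leq1/(32\la)$, Lemma \ref{lem:lower} gives
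\[
\liminf_{\eps\to0}\cE_\eps(w_\eps;B(y,R/8))\geq c\,h^Q\log\frac1{8\delta}.
\]

Consider the compact set $K=V\cap\{u\leq m+\frac78h\}\cap\cB(y,R/6)$. On a small disc centered in $B(y,R/8)$ the oscillation of $w_\eps$ is at most that of $u_\eps$, and it is zero unless the disc meets $K$. Hence $\mu(K)\geq c\,h^Q\log(1/8\delta)$. This contradicts \eqref{eq:arms} if $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:doubling}]
Put $m=u(x)$, $\varrho=t/(10\la)$ and $d=\delta\varrho/6$. Let $Y$ be a maximal $d$-separated subset of $\La\cap B(x,2\la t)$. Its cardinality is less than an integer $J$ that depends only on $\La$. Let $h_0>\osc(u,\cB(x,t))$. It suffices to show that $|u-m|<2^Jh_0$ on $\cB(x,2t)$, so suppose that this fails.

\emph{Step 1: choice of a level.} The sets $X_j=\{|u-m|\geq2^jh_0\}$, $0\leq j\leq J$, decrease. They miss $\cB(x,t)$ and meet $\cB(x,2t)$. The sets $\{y\in Y:\dist(y,X_j)\leq d\}$ also decrease, so two consecutive ones coincide, say for $j-1$ and $j$. Put $h=2^jh_0$ and $X=X_j=P^+\cup P^-$. Every point of $X_{j-1}\cap B(x,2\la t)$ is within $2d$ of $X$. In other words,
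\begin{equation}\label{eq:stable}
y\in\La\cap B(x,2\la t)\ \text{ and }\ \dist(y,X)>2d\quad\Longrightarrow\quad|u(y)-m|<h/2 .
\end{equation}

\emph{Step 2: three approaches to $X$.} Since $u$ is straight, $X$ contains a continuum of diameter at least $t$ in $\cB(x,3t)$. It has distance at least $t/2$ from $E_0=\La\cap\cB(x,t/2)$. By Lemma \ref{lem:local}, some curve in $\La\cap B(x,\la t)$ joins $E_0$ to $X$ and avoids any two prescribed closed discs of radius $10\varrho$ centered on $\La$.

Choose three such curves in turn. Stop the $i$-th one at its first point $y_i$ with $\dist(y_i,X)=\varrho$, and require the later curves to avoid $\cB(y_i,10\varrho)$. Let $P^0$ be the union of $E_0$ and the three stopped curves. Then $P^0$ is a continuum, $\dist(P^0,X)\geq\varrho$, and the discs $B(y_i,3\varrho)$ are disjoint.

\emph{Step 3: planarity.} Join $y_i$ to $X$ within $\La\cap\cB(y_i,\varrho)$, and stop at the first point $y_i'$ with $\dist(y_i',X)=3d$. By \eqref{eq:stable}, Lemma \ref{lem:arms} applies to the disc $B(y_i',\varrho/2)$, and this disc misses $P^0$. In particular $P^+$ and $P^-$ are non-empty, so they are continua.

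We now have three disjoint continua $P^+,P^-,P^0$ and three disjoint discs $B(y_i,3\varrho)$. Within the $i$-th disc, $y_i'$ is joined to each continuum by a curve that meets $P^+\cup P^-\cup P^0$ only at its endpoint. Replace each continuum by a polygonal tree in a thin connected neighborhood of it that joins the three endpoints on it, and make the nine curves polygonal. This produces a planar graph with a $K_{3,3}$ minor, which is impossible.
\end{proof}

\begin{corollary}\label{cor:doubling}
If $B(x,8\la t)$ is free, then $\mu(B(x,t))>0$ and
\[
\mu(B(x,2t))+\osc(u,B(x,2t))^Q\leq C\mu(B(x,t)).
\]
\end{corollary}

\begin{proof}
By \eqref{eq:mu-osc}, Theorem \ref{thm:doubling} and \eqref{eq:osc-mu}, the left side is at most
\[
C\osc(u,\cB(x,8t))^Q\leq C\osc(u,\cB(x,t/8\la))^Q\leq C\mu(B(x,t)).
\]
If $\mu(B(x,t))=0$, then $u$ is constant near $x$. Let $W$ be the component of $\La\setminus(E\cup F)$ containing $x$. By Theorem \ref{thm:doubling}, the set of points of $W$ near which $u\equiv u(x)$ is closed in $W$. It is also open, so $u$ is constant on $W$. But $\overline W$ meets both $E$ and $F$, because $\La\setminus F$ and $\La\setminus E$ are connected. This is a contradiction.
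\end{proof}

\section{Conformal dimension of porous subsets}\label{sec:porous}

\begin{proof}[Proof of Theorem \ref{thm:porous}]
In this proof the constants may also depend on $b$ and on the porosity constant $\kappa$ of $S$. We estimate the quantity $M_p(\sigma)$ of Theorem \ref{thm:Car}. It is enough to treat radii $r\leq r_0/2$. Indeed, a chain for a larger radius contains a chain for one of a fixed finite set of balls of radius $r_0/8$.

Let $x\in S$, and let $u$ be a potential for the condenser with center $x$ and radius $r$. By \eqref{eq:modcont}, the set $\{\frac14\leq u\leq\frac34\}$ has distance at least $2\beta r$ from $E\cup F$, where $\beta>0$ is a constant. Put
\[
S'=\{y\in S:\dist(y,E\cup F)\geq\beta r\},\qquad n(t)=\mu\{y:\dist(y,S')<t\}.
\]

Let $t\leq cr$ with $c$ small, and let $\{x_i\}$ be a maximal $2t$-separated subset of $S'$. The discs $B(x_i,t)$ are disjoint. Each contains a set $\La\cap B(y_i,\kappa t/2)$, with $y_i\in\La$, at distance at least $\kappa t/2$ from $S$. By Corollary \ref{cor:doubling},
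\[
n(t)\leq\sum_i\mu(B(x_i,3t))\leq C\sum_i\mu(B(y_i,\kappa t/2))\leq C\big(n(t)-n(\kappa t/2)\big).
\]
Iterating, and using $\mu(\La)\leq C$, we get $n(t)\leq C(t/r)^\alpha$ for a constant $\alpha>0$.

Now let $s=\sigma r$ with $\sigma$ small. For $v$ in a maximal $s$-separated subset of $S$, put $\rho(v)=2\osc(u,B(v,2bs))$ if $B(v,2bs)$ meets $\{\frac14\leq u\leq\frac34\}$, and $\rho(v)=0$ otherwise. Along a chain the intervals $u(\La\cap B(v_k,2bs))$ cover $[0,1]$. Hence $\sum_k\rho(v_k)\geq1$.

The support of $\rho$ lies in $S'$ and has at most $C\sigma^{-2}$ points. By \eqref{eq:osc-mu} and bounded overlap,
\[
\sum\rho(v)^Q\leq C\,n(9\la bs)\leq C\sigma^\alpha .
\]
For $p<Q$, H\"older's inequality gives $M_p(\sigma)\leq C\sigma^{(\alpha p-2(Q-p))/Q}$. The exponent is positive when $p$ is close to $Q$, and Theorem \ref{thm:Car} finishes the proof.
\end{proof}

\section{Symmetries and gaps}\label{sec:gaps}

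From now on $\La$ is a round group carpet with the CLP, so that $Q=\Cdim\La$.

\subsection{Blowing up an embedding}

Let $Z$ be the boundary of a non-elementary hyperbolic group $H$, or let $Z=\La$ and $H=\cG$. Let $f:Z\to\La$ be an $\eta$-QS embedding. For $x\in Z$ and small $t>0$ put
\[
\ell(x,t)=\diam f(B(x,t)\cap Z).
\]
Write $\ell=\ell(x,t)$ and let $0<\kappa\leq1/2$. A \emph{$\kappa$-gap} for the pair $(x,t)$ is a disc $B(y,\kappa\ell)$ such that
\[
y\in\La,\qquad|y-f(x)|\leq\ell/\kappa,\qquad\dist(y,f(Z))\geq2\kappa\ell .
\]

Choose a triple in $B(x,t)\cap Z$ with mutual distances comparable to $t$. Choose $a\in H$ and $b\in\cG$ such that $a^{-1}$ and $bf$ take it to $\theta$-separated triples. We call $(a,b)$ a \emph{normalization} at $(x,t)$. By (F3) the maps $bfa$ are uniformly QS. Put $\beta(w)=f(x)+\ell w$. The M\"obius transformations $b\beta$ take uniformly separated triples of the unit disc to separated triples. So they lie in a compact family that depends only on $\eta$, $Z$ and $\La$.

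\begin{lemma}\label{lem:blowup}
Let $f_n:Z\to\La$ be $\eta$-QS embeddings and let $t_n\to0$. Suppose that $(x_n,t_n)$ has no $\frac1n$-gap for $f_n$, and let $(a_n,b_n)$ be normalizations at these pairs. Then a subsequence of $b_nf_na_n$ converges uniformly to a QS homeomorphism of $Z$ onto $\La$.
\end{lemma}

\begin{proof}
Along a subsequence, $b_nf_na_n$ converges to a QS embedding $h$, and $b_n\beta_n$ converges to a M\"obius transformation $\beta_\infty$. Suppose that $h$ is not onto. Then there is a disc $D$, centered at some $y\in\La$, whose closure misses $h(Z)$ and $\beta_\infty(\infty)$.

For large $n$ the set $b_n^{-1}(D)$ misses $f_n(Z)$. It contains the disc of radius $c\ell_n$ about $y_n=b_n^{-1}(y)\in\La$, and $|y_n-f_n(x_n)|\leq C\ell_n$. Here $\ell_n=\ell(x_n,t_n)$, and $c,C$ do not depend on $n$. This gives a $\frac1n$-gap for large $n$, a contradiction.
\end{proof}

\begin{corollary}\label{cor:blowup}
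Suppose that $\Cdim Z\geq Q$ and that $f:Z\to\La$ is a QS embedding. Then there are $a_n\in H$ and $b_n\in\cG$ such that the maps $b_nfa_n$ are uniformly QS and converge uniformly to a QS homeomorphism $Z\to\La$.
\end{corollary}

\begin{proof}
If, for some $\kappa$, all pairs $(x,t)$ with $t$ small enough had a $\kappa$-gap, then $f(Z)$ would be porous. Since $\Cdim f(Z)\geq Q$, Theorem \ref{thm:porous} rules this out. So Lemma \ref{lem:blowup} applies with $f_n=f$.
\end{proof}

\subsection{Regular pairs}

Now let $f:\La\to\La$ be an $\eta$-QS embedding. From here on, constants may depend on $\eta$ and $\La$, but not otherwise on $f$. We will use two standard consequences of quasisymmetry.

\begin{itemize}
\item[(Q1)] Suppose that $|x-x'|\leq At$ and $t'\leq At$. Then $\ell(x',t')/\ell(x,t)$ is bounded in terms of $A$, and for fixed $A$ it tends to $0$ uniformly with $t'/t$.
\item[(Q2)] Suppose that $|f(x)-f(x')|\leq A\ell(x,t)$. Then $|x-x'|/t$ is bounded in terms of $A$, by a bound that tends to $0$ with $A$.
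\end{itemize}

Given $\tau>0$, call $(x,t)$ \emph{regular} if there is $g\in\cG$ with
\[
|f-g|\leq\tau\,\ell(x,t)\qquad\text{on }\La\cap B(x,20t).
\]
We call $g$ a \emph{model} of $f$ at $(x,t)$. Otherwise the pair is \emph{irregular}.

\begin{lemma}\label{lem:models}
If $\tau$ is small enough, the following holds. Let $g,g'$ be models at $(x,t)$ and $(x',t')$, where $|x-x'|\leq12t$ and $t/2\leq t'\leq2t$. Then $g=g'$.
\end{lemma}

\begin{proof}
On $\La\cap B(x',t')$ both $g$ and $g'$ are within $C\tau\ell(x',t')$ of $f$. Let $(a,b)$ be a normalization at $(x',t')$. Then $bga$ and $bg'a$ are within $C\tau$ of $bfa$ on $a^{-1}(\La\cap B(x',t'))$. This set contains the normalized triple. It also contains $\La\cap D$ for a disc $D$ of fixed radius centered on $\La$.

For small $\tau$, both maps therefore take a $\theta$-separated triple to a $\theta/2$-separated triple. Since $\cG$ is discrete, they lie in a fixed finite subset of $\cG$. No open subset of $\La$ is contained in a circle. So, by compactness, distinct elements of this finite set differ by a definite amount on every such set $\La\cap D$. For small $\tau$ this forces $bga=bg'a$.
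\end{proof}

Fix $\tau\leq1/4$ as in Lemma \ref{lem:models}. In particular, models are unique. By (Q1) and (Q2) we may also assume that, for $\xi\in\La\cap B(x,4t)$ and $\xi'\in\La$,
\begin{equation}\label{eq:tau}
|f(\xi)-f(\xi')|\leq2\tau\ell(x,t)\quad\Longrightarrow\quad|\xi-\xi'|\leq t/10 .
\end{equation}

\begin{lemma}\label{lem:gap}
There are $\kappa>0$ and $t_0\in(0,r_0/2)$ such that every irregular pair $(x,t)$ with $t\leq t_0$ has a $\kappa$-gap.
\end{lemma}

\begin{proof}
Otherwise there are $f_n$ and irregular pairs $(x_n,t_n)$ as in Lemma \ref{lem:blowup}. By Theorem \ref{thm:BKM}, the limit $h$ of $b_nf_na_n$ belongs to $\cG$. Put $g_n=b_n^{-1}ha_n^{-1}$. Then $b_nf_n-b_ng_n\to0$ uniformly on $\La$.

The maps $b_n\beta_n$ lie in a compact family, so the spherical distance between $\beta_n^{-1}f_n$ and $\beta_n^{-1}g_n$ tends to $0$ uniformly on $\La$. On $\La\cap B(x_n,20t_n)$ the maps $\beta_n^{-1}f_n$ are uniformly bounded. Hence $|f_n-g_n|=o(\ell_n)$ there. So $(x_n,t_n)$ is regular for large $n$, a contradiction.
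\end{proof}

For each irregular pair $(x,t)$ with $t\leq t_0$ fix a $\kappa$-gap $U(x,t)$. Its points $y$ satisfy
\begin{equation}\label{eq:depth}
\kappa\,\ell(x,t)\leq\dist(y,f(\La))\leq|y-f(x)|\leq2\ell(x,t)/\kappa .
\end{equation}
Together with (Q1) and (Q2) this shows that
\begin{equation}\label{eq:overlap}
U(x,t)\cap U(x',t')\neq\emptyset\quad\Longrightarrow\quad|x-x'|\leq Ct\ \text{ and }\ t/C\leq t'\leq Ct .
\end{equation}

Fix $L\geq4/\kappa$ so large that $\ell(x',t')$ and $|f(x')-f(x)|$ are at most $L\ell(x,t)/4$ whenever $|x-x'|\leq20t$ and $t'\leq2t$. The disc $B(f(x),L\ell(x,t))$ is the \emph{envelope} of $(x,t)$. It contains $U(x,t)$.

\section{$\La$ is QS co-Hopfian}\label{sec:cohopf}

\subsection{The main estimate}

Fix a condenser $(E,F)$, with potential $u$ and energy measure $\mu$. Fix $z_0\in\La\setminus(E\cup F)$ and put
\[
R_0=\frac{\dist(z_0,E\cup F)}{100\la},\qquad\Omega=B(z_0,R_0),\qquad\Omega_0=B(z_0,R_0/4).
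\]
By Corollary \ref{cor:doubling} there is $\alpha>0$ with the following property. If $x,y\in\La$ and $B(y,s')\subset B(x,s)\subset\Omega$, then $\mu(B(y,s'))>0$ and
\begin{equation}\label{eq:poly}
\mu(B(x,s))+\osc(u,B(x,s))^Q\leq C(s/s')^\alpha\mu(B(y,s')).
\end{equation}

A \emph{scale function} is a $\frac1{100}$-Lipschitz function $T:\La\to(0,t_0]$. Given $T$, choose a maximal family of disjoint discs $B(x_i,t_i/4)$ with $x_i\in\La$ and $t_i=T(x_i)$. The family is finite, and the discs $B(x_i,t_i)$ cover $\La$. We call the pairs $(x_i,t_i)$ the \emph{cells} of $T$. For a regular cell, $g_i$ denotes the model. Put
\[
\Sigma_T=\bigcup_{i\text{ regular}}g_i\big(\La\cap\cB(x_i,3t_i)\big),\qquad U_T=\bigcup_{i\text{ irregular}}U(x_i,t_i).
\]

\begin{lemma}[Main Estimate]\label{lem:main}
There are constants $C$ and $M\geq2$ with the following property. Let $T$ be a scale function such that
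\begin{itemize}
\item[(i)] every cell with $B(x_i,2t_i)\cap(E\cup F)\neq\emptyset$ is regular and has the identity as its model;
\item[(ii)] the envelope of every irregular cell is contained in $\Omega$.
\end{itemize}
Then
\begin{equation}\label{eq:main}
\mu(\La\setminus\Sigma_T)\leq C\mu(U_T).
\end{equation}
Moreover, if $(x,s)$ is irregular, $s\leq t_0$, and $T\leq s/M$ on $\La\cap B(x,Ms)$, then $U(x,s)$ is disjoint from $\Sigma_T\cup U_T$.
\end{lemma}

Thus the gaps at scales well above $T$ are controlled by the gaps at scale $T$. The lemma is proved in Section \ref{sec:proof}. We use it twice.

\subsection{Embeddings close to the identity}

\begin{proposition}\label{prop:local}
For every $\eta$ there is $\delta_1>0$ such that every $\eta$-QS embedding $f:\La\to\La$ with $\sup_\La|f-\mathrm{id}|\leq\delta_1$ is the identity on $\La\cap\Omega_0$.
\end{proposition}

\begin{proof}
Put $q=2M+200$. We choose, in this order, a large integer $J$, the number $N=Jq+200$, a small $t_*\leq t_0$, and a small $\delta_1$. The constants $C$ below do not depend on these choices. Let $A=\La\cap\overline{\Omega}_0$, and let $\mathcal T$ be the set of pairs $(x,s)$, with $x\in\La$ and $s>0$, such that
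\[
\min\{t_*,\dist(x,A)/N\}\leq s\leq t_* .
\]
We claim that every pair in $\mathcal T$ is regular with the identity as its model. Letting $s\to0$ for $x\in A$ then proves the proposition.

\emph{Step 1: a largest irregular pair.} For small $\delta_1$ the claim holds when $s\geq t_*/4$. By Lemma \ref{lem:models}, if $(x,s')$ is regular for all $s'\in[s,t_*]$, then the model at $(x,s)$ is the identity. So if the claim fails, $\mathcal T$ contains irregular pairs. Choose one, $(x_0,s_0)$, whose radius is more than half the supremum of the radii of such pairs. Then $s_0<t_*/4$ and $\dist(x_0,A)\leq Ns_0$. All pairs in $\mathcal T$ with $s\geq2s_0$ are regular, with the identity as model.

In particular this is true for all pairs $(x,T_*(x))$, where
\[
T_*(x)=\min\big\{t_*,\ \max\{2s_0,\dist(x,A)/N\}\big\}.
\]
On $\La\cap B(x_0,Ns_0)$ we have $T_*=2s_0$. For $x$ in this set, regularity with $\tau\leq1/4$ gives
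\begin{equation}\label{eq:sizes}
s_0\leq\ell(x,2s_0)\leq8s_0,\qquad|f(x)-x|\leq2s_0 .
\end{equation}

\emph{Step 2: nested scale functions.} For $1\leq j\leq J$ define
\[
T_j(x)=\min\Big\{T_*(x),\ M^{-j}s_0+\tfrac1{100}\dist\big(x,B(x_0,jqs_0)\big)\Big\}.
\]
This is a scale function, and it equals $T_*$ outside $B(x_0,(jq+200)s_0)$. So every irregular cell $(x,s)$ of $T_j$ satisfies
\begin{equation}\label{eq:cells}
|x-x_0|\leq(jq+200)s_0,\qquad M^{-j}s_0\leq s\leq2s_0 .
\end{equation}
The pair $(x_0,s_0)$ satisfies \eqref{eq:cells} with $j=0$. By \eqref{eq:sizes}, the envelopes of all these pairs lie in a disc $B(x_0,CJs_0)$. If $t_*$ is small in terms of $J$, this disc lies in $\Omega$, and each $T_j$ satisfies (i) and (ii).

Suppose that $(x,s)$ satisfies \eqref{eq:cells} with an index $k<j$. By the choice of $q$ we have $B(x,Ms)\subset B(x_0,jqs_0)$. On this disc $T_j=M^{-j}s_0\leq s/M$.

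\emph{Step 3: growth.} Put $V_0=U(x_0,s_0)$ and $V_j=V_{j-1}\cup U_{T_j}$. By Step 2 and Lemma \ref{lem:main}, $V_{j-1}$ is disjoint from $\Sigma_{T_j}\cup U_{T_j}$. Hence \eqref{eq:main} gives
\[
\mu(V_{j-1})\leq C\mu(U_{T_j})=C\big(\mu(V_j)-\mu(V_{j-1})\big).
\]
The disc $V_0$ has radius at least $s_0/C$, by \eqref{eq:sizes} and (Q1). Using \eqref{eq:poly} we obtain
\[
(1+1/C)^J\mu(V_0)\leq\mu(V_J)\leq\mu(B(x_0,CJs_0))\leq CJ^\alpha\mu(V_0).
\]
Since $\mu(V_0)>0$, this is false for large $J$.
\end{proof}

\subsection{Embeddings that fix an open set}

\begin{proposition}\label{prop:global}
A QS embedding $f:\La\to\La$ that is the identity on a non-empty open subset of $\La$ is onto.
\end{proposition}

\begin{proof}
The fixed point pairs of loxodromic elements of $\cG$ are dense in $\La\times\La$. After conjugating by such an element, we may assume that $f$ is the identity on $\La\setminus\Omega_0$. Then $f(\La\cap\Omega_0)\subset\Omega_0$.

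Suppose that $f$ is not onto. Then there is a disc $D\subset\Omega_0$, centered on $\La$, at positive distance from $f(\La)$. By \eqref{eq:poly}, $\mu(D)>0$.

Take a constant scale function $T\equiv t$, and let $\ell_t=\sup_x\ell(x,t)$, which tends to $0$ with $t$. A cell with $B(x_i,20t)\cap\Omega_0=\emptyset$ is regular, with the identity as model. So (i) and (ii) hold for small $t$. The set $\Sigma_T$ lies within $\tau\ell_t$ of $f(\La)$, so it misses $D$ for small $t$. By \eqref{eq:main} and \eqref{eq:depth},
\[
\mu(D)\leq C\mu(U_T)\leq C\mu\{y:0<\dist(y,f(\La))\leq2\ell_t/\kappa\}.
\]
The right side tends to $0$ with $t$, because $\mu$ is finite. This is a contradiction.
\end{proof}

\subsection{Proofs of the theorems}

\begin{proof}[Proof of Theorem \ref{thm:main}]
By Section \ref{sec:prelim} we may assume that $\La$ is a round group carpet. Let $f:\La\to\La$ be a QS embedding. By Corollary \ref{cor:blowup} and Theorem \ref{thm:BKM}, there are $a_n,b_n,h\in\cG$ such that the maps $f_n=h^{-1}b_nfa_n$ are uniformly QS and converge uniformly to the identity. By Proposition \ref{prop:local}, $f_n$ is the identity on $\La\cap\Omega_0$ for large $n$. By Proposition \ref{prop:global} it is onto. Hence $f$ is onto, and it is M\"obius by Theorem \ref{thm:BKM}.
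\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:equality}]
Identify $\partial G$ with a round group carpet $\La$. A quasi-isometric embedding induces a QS embedding $f:\partial H\to\La$. By Corollary \ref{cor:blowup} there is a QS homeomorphism $h:\partial H\to\La$. By Theorem \ref{thm:main}, $fh^{-1}$ is onto. So $f$ is onto, and (F2) applies.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:algebraic}]
By a theorem of Thurston, finitely generated subgroups of a convex cocompact Kleinian group with non-empty domain of discontinuity are convex cocompact, see \cite{Mor}. So $H$ is hyperbolic and $H\to G$ is a quasi-isometric embedding. It is not a quasi-isometry, because the index is infinite. Now apply Theorem \ref{thm:equality}. The last assertion follows because finite index subgroups have the same boundary as $G$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:examples}]
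The group $W_m$ is generated by the reflections in the faces of the regular hyperideal tetrahedron in $\mathbb H^3$ with dihedral angles $\pi/m$. It is convex cocompact, and its limit set $\La_m$ is a round carpet. This carpet has the CLP by \cite[Sections 1.2 and 8]{BK13}. So Theorem \ref{thm:main} and (F2) apply.

If $W_{m'}$ is quasi-isometric to $W_m$, then by Theorem \ref{thm:BKM} it embeds in the M\"obius group of $\La_m$. That group contains $W_m$ with finite index, so the orders of its torsion elements are bounded. Hence each quasi-isometry class contains only finitely many of the groups $W_m$.
\end{proof}

\section{Proof of the main estimate: Lemma \ref{lem:main}}\label{sec:proof}

Write $\ell_i=\ell(x_i,t_i)$. Call two cells \emph{neighbors} if $|x_i-x_k|\leq5(t_i+t_k)$. Since $T$ is $\frac1{100}$-Lipschitz, neighbors satisfy
\[
t_k\leq\tfrac{21}{19}t_i,\qquad|x_i-x_k|\leq11t_i,\qquad B(x_i,4t_i)\subset B(x_k,20t_k).
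\]
Each cell has a bounded number of neighbors. By Lemma \ref{lem:models}, regular neighbors have the same model.

\subsection{Disjointness}

\begin{lemma}\label{lem:inj}
Let $i,k$ be regular cells. Suppose that $g_i(\xi)=g_k(\xi')$, where $\xi\in\La\cap B(x_i,4t_i)$ and $\xi'\in\La\cap B(x_k,4t_k)$. Then $g_i=g_k$.
\end{lemma}

\begin{proof}
We may assume that $\ell_k\leq\ell_i$. Then $|f(\xi)-f(\xi')|\leq2\tau\ell_i$, so $|\xi-\xi'|\leq t_i/10$ by \eqref{eq:tau}. Hence the two cells are neighbors.
\end{proof}

We now prove the last assertion of Lemma \ref{lem:main}. Let $(x,s)$ be as in that assertion, and put $\ell=\ell(x,s)$. If $M$ is larger than the constant in \eqref{eq:overlap}, then $U(x,s)$ misses $U_T$.

Suppose that $g_i(\xi)\in U(x,s)$ for a regular cell $i$ and a point $\xi\in\La\cap\cB(x_i,3t_i)$. By \eqref{eq:depth},
\[
\kappa\ell\leq\tau\ell_i,\qquad|f(\xi)-f(x)|\leq\tau\ell_i+2\ell/\kappa .
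\]
There are two cases.
\begin{itemize}
\item If $\tau\ell_i\geq2\ell/\kappa$, then $|\xi-x|\leq t_i/10$ by \eqref{eq:tau}. So $t_i\leq2T(x)\leq2s/M$.
\item If $\tau\ell_i<2\ell/\kappa$, then $|\xi-x|\leq Cs$ by (Q2). For $M>C$ this gives $t_i\leq2T(\xi)\leq2s/M$.
\end{itemize}
In both cases $|x_i-x|\leq Cs$ and $t_i\leq2s/M$, with $C$ independent of $M$. For large $M$, (Q1) gives $\ell_i<\kappa\ell$. This contradicts $\kappa\ell\leq\tau\ell_i$. So $U(x,s)$ also misses $\Sigma_T$.

\subsection{Change of variables}

Identify the disc $B(y,s)$ with the point $(y,s)$. The measure $s^{-3}dy\,ds$ in \eqref{eq:energy} is invariant under every M\"obius transformation, on the set of discs whose closures miss its pole. This is clear for similarities. The inversion $z\mapsto1/\bar z$ acts by
\[
(y,s)\mapsto\frac{(y,s)}{|y|^2-s^2},
\]
with Jacobian of absolute value $(|y|^2-s^2)^{-3}$, so it is also true for the inversion.

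The pole of any $g\in\cG$ lies outside $\La$. So on small discs that meet $\La$, each of the finitely many models $g_i$ changes radii by a bounded factor. It therefore changes the weight $s^\eps$ by a factor $1+o(1)$ as $\eps\to0$. Also,
\[
\osc(w\circ g,D)=\osc(w,g(D)).
\]

\subsection{The competitor}

Let $\chi_i=\chi_{x_i,t_i}$ be the cutoff functions of Lemma \ref{lem:cutoff}. Their sum is at least $1$ on $\La$. Put $\vartheta_i=\chi_i/\sum_k\chi_k$ and
\[
w_\eps=\sum_i\vartheta_ih_i,\qquad
h_i=\begin{cases}u_\eps\circ g_i&\text{if $i$ is regular},\\ u(f(x_i))&\text{if $i$ is irregular}.\end{cases}
\]
These functions are continuous and take values in $[0,1]$. By (i), $w_\eps=u_\eps$ on $E\cup F$. Let $Y$ be the union of the discs $B(x_i,3t_i)$ over the irregular cells. We estimate the energy of $w_\eps$ off $Y$ and on $Y$. Only discs $D$ that meet $\La$ and have radius less than $\min_it_i/10$ need be considered.

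\emph{Discs centered outside $Y$.} The cells $i$ for which $\vartheta_i$ is not identically zero on $D$ are regular, and they are neighbors of each other. So they have a common model $g_D$. We have $w_\eps=u_\eps\circ g_D$ on $D\cap\La$, and $D\subset B(x_i,3t_i)$ for each such $i$.

The map $D\mapsto g_D(D)$ is injective. Indeed, if $g_D(D)=g_{D'}(D')$, then Lemma \ref{lem:inj}, applied to the preimages of a point of $\La$ in this disc, gives $g_D=g_{D'}$. The image discs are small and meet the compact set $\Sigma_T$. By the change of variables above,
\[
\cE_\eps(w_\eps;\C\setminus Y)\leq(1+o(1))\,\mu_\eps(K)+o(1)
\]
for every fixed compact neighborhood $K$ of $\Sigma_T$. Letting $\eps\to0$ and then shrinking $K$, we get
\begin{equation}\label{eq:good}
\limsup_{\eps\to0}\cE_\eps(w_\eps;\C\setminus Y)\leq\mu(\Sigma_T).
\end{equation}

\emph{Discs centered in $B(x_i,3t_i)$, with $i$ irregular.} Let $O_i$ be the envelope of the cell, and put $a_i=\osc(u,O_i)$. We have $D\subset B(x_i,4t_i)$, and only neighbors $k$ of $i$ contribute to $w_\eps$ on this disc. By the choice of $L$, the points $f(x_k)$ lie in $\cB(f(x_i),L\ell_i/2)$. So do the sets $g_k(\La\cap B(x_i,4t_i))$ for regular $k$. Hence
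\[
|h_k-u(f(x_i))|\leq a_i+o(1)\qquad\text{on }\La\cap B(x_i,4t_i).
\]
Writing $w_\eps-u(f(x_i))=\sum_k\vartheta_k\big(h_k-u(f(x_i))\big)$, we find that
\[
\osc(w_\eps,D)\leq\sum_k\osc(h_k,D)+C(a_i+o(1))\sum_k\osc(\chi_k,D),
\]
where both sums run over the neighbors of $i$.

Raise this to the power $Q$ and integrate. Use the change of variables for the first sum and Lemma \ref{lem:cutoff} for the second. This gives
\begin{equation}\label{eq:bad}
\limsup_{\eps\to0}\cE_\eps(w_\eps;B(x_i,3t_i))\leq C\big(\mu(O_i)+a_i^Q\big)\leq C\mu(U(x_i,t_i)).
\end{equation}
The last inequality follows from (ii) and \eqref{eq:poly}.

\emph{Conclusion.} The discs $B(x_i,t_i/4)$ are disjoint, so by \eqref{eq:overlap} the gaps $U(x_i,t_i)$ have bounded overlap. Combining \eqref{eq:min}, \eqref{eq:good} and \eqref{eq:bad},
\[
\mu(\La)\leq\liminf_{\eps\to0}\cE_\eps(w_\eps)\leq\mu(\Sigma_T)+C\mu(U_T).
\]
This is \eqref{eq:main}, and Lemma \ref{lem:main} is proved. \qed

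\section{Remarks and Open Problems}\label{sec:remarks}

\subsection{The hypotheses}

We assumed that $G$ is Kleinian in order to have a round model of its boundary. Kapovich and Kleiner \cite{KK} showed that Cannon's conjecture implies that hyperbolic groups with carpet boundary are virtually Kleinian, and a proof of that conjecture was recently announced in \cite{OAI}. We have not used it.

The CLP is a more serious restriction; see \cite{BK15} for constructions of hyperbolic groups without it. In its absence a potential may be constant on an open set, and a gap placed there would cost no energy. Our proof does not cover this situation.

\begin{question}
Is every hyperbolic group with Sierpi\'nski carpet boundary quasi-isometrically co-Hopfian?
\end{question}

\subsection{Other boundaries}

The decisive use of planarity is in Step 3 of the proof of Theorem \ref{thm:doubling}. Theorem \ref{thm:BKM} holds in all dimensions, so the doubling property is the main obstacle to treating Sierpi\'nski spaces.

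\begin{question}
Let $X$ be a compact hyperbolic manifold of dimension at least $4$ with non-empty totally geodesic boundary. Is $\partial\pi_1(X)$ QS co-Hopfian?
\end{question}

Menger curve boundaries are not treated in this paper.

\end{document}
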